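\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bg}{\mathbf g}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title[Measure rigidity on character varieties]{Measure rigidity for monodromy actions on character varieties}
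\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe all ergodic invariant measures for the monodromy group of an algebraic family of curves, acting on the character variety of the fiber with target any compact connected Lie group. Each one is the normalized volume of an immersed real-analytic submanifold. Nothing is assumed about Lyapunov exponents, expansion gaps or conditional measures. If the submanifold has no isometric directions, its closure is an algebraic subvariety of the moduli space of bundles. Orbit closures that lie in one stratum and meet no isometric direction are algebraic as well.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed oriented surface, $K$ a compact connected Lie group, and $\fX=\Hom(\pi_1\Sigma,K)/K$. We study the action on $\fX$ of the monodromy group $\Gamma$ of an algebraic family of curves diffeomorphic to $\Sigma$. Up to finite index, these groups include the mapping class group, lattice Veech groups, and the monodromy groups of Lefschetz pencils and of Kodaira fibrations.

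The main result, Theorem~\ref{thm:main}, says that every ergodic $\Gamma$-invariant probability measure on $\fX$ is the normalized volume of an immersed real-analytic submanifold. It holds for every $K$, for every family, and on every stratum of $\fX$.

\paragraph{Isometric directions.}
Each curve of the family puts a complex structure on the strata of $\fX$. The tangent vectors on which this structure does not vary form the \emph{Forni subspace}, and $\Gamma$ acts on them isometrically. Such directions produce invariant measures that are not algebraic (Remark~\ref{rmk:scope}). By Theorem~\ref{thm:alg} there is no other obstruction: if the submanifold has no Forni directions, its closure is an algebraic subvariety of the moduli space of bundles. Theorem~\ref{thm:orbits} gives the same conclusion for orbit closures that lie in one stratum and on which the Forni subspace vanishes. We do not classify the remaining orbit closures.

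\paragraph{The proof.}
Stable manifolds and their conditional measures play no role. We first replace $\fX$ by the smallest analytic manifold carrying the measure, and divide locally by the isometric directions (\S\ref{sec:hull}). Three arguments follow.

First, we blur the measure by a small Gaussian whose shape is the Hodge metric. Averaged over scales, the information that survives is subharmonic on the base of the family. The equality case forces tangent measures to be Lebesgue measures on planes that are complex for every curve of the family (\S\ref{sec:tangent}).

Second, being tangent to such planes is a differential system of finite type. We approximate the measure by almost-solutions of this system and show that any nonzero error could be reduced. So the measure lies on an exact solution (\S\ref{sec:sheets}). This is the main step.

Third, a defect measure gives absolute continuity, and a superharmonic function built from a Dirichlet form shows that the density is constant (\S\ref{sec:density}).

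\paragraph{Relation to other works.}
Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFRH26} prove that an invariant measure is smooth if the random walk has uniform gaps, a Margulis function and non-concentrated stable directions, and if the stable conditional measures are of Lebesgue class. They plan to combine this with \cite{BEFRH25} to obtain a rigidity theorem for the actions considered here; see also \cite[\S6]{Fil25}. To our knowledge that proof has not appeared, and we use neither paper. The general theorems of \cite{BRH,BZ,DDZ} require dimension two, or expansion hypotheses which fail in the presence of a Forni subspace.

For the full mapping class group, Dehn twists give ergodicity of the volume \cite{Gol97,PiX} and dense orbits for $K=\mathrm{SU}(2)$ \cite{PrX}. Invariant measures on Deroin--Tholozan components are studied in \cite{BM}, and Lyapunov exponents for two Veech groups in \cite{FGLM}. When $K$ is a torus the problem is homogeneous \cite{BQ,EL}. Our three theorems are modeled on those of Eskin--Mirzakhani \cite{EM}, Filip \cite{Fil16b} and Eskin--Mirzakhani--Mohammadi \cite{EMM}.

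Several ingredients come from elsewhere. Section~\ref{sec:hodge} adapts Forni's variational formulas \cite{For} and Filip's form of Deligne semisimplicity \cite{Fil16a}. Analytic envelopes of measures appear in \cite{AEM}, and averaging blow-ups over scales is due to Furstenberg and Hochman \cite{Hoc}. The Gaussian identities are known from information theory \cite{PP} and stochastic localization \cite{Eld}, and their equality case is a variant of the Kac--Bernstein theorem. The finite type property recalls Verbitsky's trianalytic subvarieties \cite{Ver}, and \S\ref{sec:sheets} follows the pattern of De Giorgi's improvement of flatness. Expansion of covectors was used microlocally in \cite{DeDo}. The treatment of isometric directions follows Katok--Spatzier \cite{KS}.

\section{Assumptions and results}

Manifolds are second countable, but need not be connected or complete. Analytic means real-analytic.

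\subsection{The total space}\label{ssec:total}

Let $\Sigma$ have genus at least two, and fix an invariant inner product on the Lie algebra $\mathfrak k$ of $K$. The conjugacy class of the centralizer $Z(\rho)$ partitions $\fX$ into finitely many strata. Each stratum $M$ is an analytic symplectic manifold preserved by mapping classes, with tangent spaces $H^1(\Sigma,\mathfrak k_\rho)^{Z(\rho)}$; see \cite{Gol84,Hue}. A complex structure on $\Sigma$ gives, through the Hodge star, an analytic K\"ahler structure on $M$. It also identifies $\fX$ with a projective moduli space of semistable $K_{\mathbb C}$-bundles, holomorphically on each stratum \cite{NS,Ram}.

Take a smooth projective family of curves over a smooth connected quasi-projective base. By the Lefschetz theorem we can restrict it to a curve, and then remove finitely many points, without changing the monodromy group. We therefore assume that the base is $\Gamma\backslash\DD$, where $\Gamma$ is a torsion-free lattice acting on the hyperbolic disc $\DD$. The group $\Gamma$ acts on $\fX$ through the monodromy. Fix a point $o\in\DD$.

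\subsection{Dynamical assumptions}

\begin{definition}[Hodge actions]
A \emph{Hodge bundle} over an analytic $\Gamma$-manifold is an analytic $\Gamma$-vector bundle with an invariant analytic symplectic form $\omega$ and analytic complex structures $J_b$, $b\in\DD$, such that:
\begin{itemize}
\item $g_b=\omega(\cdot,J_b\cdot)$ is a metric, and $\gamma_*J_b=J_{\gamma b}$;
\item on each fiber, $b\mapsto J_b$ is a holomorphic map to the Siegel space.
\end{itemize}
The \emph{Forni subspace} of a fiber is $\{v: J_bv\text{ is independent of }b\}$. An analytic action on $M$ is a \emph{Hodge action} if $TM$ is a Hodge bundle.
\end{definition}

The action on each stratum of $\fX$ is a Hodge action, because the cohomology of an orthogonal local system is a polarized variation of Hodge structure of weight one. An ergodic measure on $\fX$ lives on one stratum.

\subsection{Main theorems}

\begin{theorem}[Measure rigidity]\label{thm:main}
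Let $\nu$ be an ergodic invariant probability measure for a Hodge action on $M$. There are an analytic $\Gamma$-manifold $Y$ and an equivariant analytic immersion $\iota\colon Y\to M$, injective outside a null set, with the following properties.
\begin{itemize}
\item[(i)] There is an invariant analytic splitting $TY=V\oplus F$. The bundle $F$ is integrable and lies in the Forni subspace. The bundle $V$ is orthogonal to the Forni subspace and invariant under every $J_b$.
\item[(ii)] The Riemannian volume of $\iota^*g_b$ is finite and independent of $b$, and $\nu$ is its normalized image.
\end{itemize}
\end{theorem}

\begin{theorem}[Algebraicity]\label{thm:alg}
Let $M$ be a stratum of $\fX$, and suppose $F=0$ in Theorem~\ref{thm:main}. Then for every $b$, the support of $\nu$ in $\fX$ is a projective subvariety of the moduli space of semistable bundles on the curve over $b$, and $\nu$ is its normalized symplectic volume.
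\end{theorem}

\begin{theorem}[Orbit closures]\label{thm:orbits}
For a Hodge action on $M$, suppose that the closure of the orbit $\Gamma x$ in $M$ is compact and that the Forni subspace vanishes at each of its points. Then this closure is $\iota(Y)$, for a compact manifold $Y$ as in Theorem~\ref{thm:main} with $F=0$.
\end{theorem}

\begin{remark}[Scope]\label{rmk:scope}\leavevmode
\begin{enumerate}
\item If a group contains a monodromy group with finite index, each of its ergodic measures is a finite average of measures as in Theorem~\ref{thm:main}. This covers the mapping class group.
\item We have $F=0$ whenever $\nu$ has no zero Lyapunov exponent. Theorems~\ref{thm:alg} and~\ref{thm:orbits} allow zero exponents as well.
\item The case $F\ne0$ occurs. For the family $y^5=x(x-1)(x-t)$, the space $H^1(\Sigma,\R)$ has a summand $\mathbb C^2$ on which the monodromy is unitary, with closure containing $\mathrm{SU}(2)$. For $K=\mathrm U(1)$, the round $3$-spheres in this summand give ergodic measures on $\fX=H^1(\Sigma,\R/\mathbb Z)$.
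\end{enumerate}
\end{remark}

\section{Invariant subbundles}\label{sec:hodge}

\subsection{The structure equations}

Fix a fiber of a Hodge bundle and write $b=b_1+\sqrt{-1}\,b_2$. The endomorphisms $\theta_i=g_b^{-1}\partial_ig_b=J^{-1}\partial_iJ$ are self-adjoint and anticommute with $J=J_b$. Holomorphy means $\partial_2J=J\partial_1J$, up to a choice of orientation that plays no role. Hence
\begin{equation}\label{eq:structure}
\begin{gathered}
\theta_1=-\partial_2J,\qquad \theta_2=\partial_1J=J\theta_1,\qquad \partial_1\theta_1+\partial_2\theta_2=0,\\
\theta_1^2=\theta_2^2,\qquad\theta_1\theta_2=-\theta_2\theta_1 .
\end{gathered}
\end{equation}
The Forni subspace is $\bigcap_b\ker\theta_1(b)$. It is $J_b$-invariant, and $g_b$ is independent of $b$ on it. Its orthogonal complement, for $\omega$ or for any $g_b$, is spanned by the images $R_b$ of the $\theta_1(b)$.

By the Schwarz lemma, $\theta$ is bounded in the hyperbolic metric by a constant depending only on the rank. Cauchy estimates give the same for its derivatives. In particular $\gamma$ distorts $g_o$ by at most $e^{Cd(o,\gamma o)}$, uniformly over all fibers.

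\begin{lemma}[Commutation]\label{lem:comm}\leavevmode
\begin{itemize}
\item[(a)] If the Forni subspace vanishes, an endomorphism commutes with all $\theta_i(b)$ if and only if it commutes with all $J_b$.
\item[(b)] Fix $b$. Let $S$ be a symmetric bilinear map from a $\theta_i$-invariant subspace to the fiber. If each $S(\cdot,v)$ commutes with $\theta_1$ and $\theta_2$, then $\theta_1S=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The $\theta_i$ are derivatives of $J$, which gives one direction. If $A$ commutes with them, then $[A,J_b]$ is independent of $b$. It vanishes on every $R_b$, since $\theta_2=J\theta_1$.

(b) Both $\theta_1\theta_2S(v,w)$ and $\theta_2\theta_1S(v,w)$ equal $S(\theta_1v,\theta_2w)$. By \eqref{eq:structure} they vanish, so $J\theta_1^2S=0$.
\end{proof}

\begin{lemma}[No flux]\label{lem:flux}
Let $\beta_\xi$ be $C^1$ one-forms on $\DD$, depending measurably and equivariantly on a point $\xi$ of a probability-preserving $\Gamma$-space. If they are uniformly bounded in the hyperbolic metric and $\dv\beta_\xi\ge0$, then $\dv\beta_\xi=0$ almost surely.
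\end{lemma}

\begin{proof}
The average $\EE\beta$ descends to $\Gamma\backslash\DD$. This surface has finite area, so it has compactly supported cutoffs $\chi_n\uparrow1$ with $\int|d\chi_n|\to0$. Then $\int\chi_n\,\EE\dv\beta=-\int\langle d\chi_n,\EE\beta\rangle\to0$.
\end{proof}

\subsection{Semisimplicity}

Let $\nu$ be an ergodic invariant probability measure on $Y$, and let $V$ be a Hodge bundle over $Y$ whose Forni subspace vanishes $\nu$-a.e. An \emph{extension} is a probability-preserving $\Gamma$-space having $(Y,\nu)$ as a factor. A bundle is \emph{isometric} if it has an invariant measurable metric. Let $\cC\subset\End V$ be the commutant of the $J_b$. It is isometric, because the norm that $g_b$ induces on it does not depend on $b$.

\begin{proposition}[Semisimplicity]\label{prop:semi}
The following hold over any extension. Let $I$ be an isometric bundle.
\begin{itemize}
\item[(i)] An invariant measurable subbundle of $V\oplus I$ is the sum of a subbundle of $I$ and a subbundle of $V$ invariant under all $J_b$.
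\item[(ii)] The projectivizations of $V\cong V^*$ and of $\End V/\cC$ carry no nonzero equivariant family of finite measures.
\item[(iii)] Equivariant linear maps $I\to V$, $V\to I$ and $I\to\End V/\cC$ vanish.
\end{itemize}
\end{proposition}

\begin{proof}
Extend $\theta_i$ by zero on $I$, and let it act on $\End V$ by commutators. Let $L$ be an invariant subbundle of $V\oplus I$ or of $\End V$, with $g_b$-orthogonal projection $P$. Differentiation gives $\partial_iP=P\theta_i(1-P)$. By \eqref{eq:structure}, the bounded form $\sum\tr(P\theta_i)\,db_i$ has divergence $\sum\|(1-P)\theta_iP\|^2$. By Lemma~\ref{lem:flux}, $P$ commutes with the $\theta_i$, and so it is independent of $b$.

For (i), it follows that $P$ preserves $I$ and $V$, and $P|_V\in\cC$ by Lemma~\ref{lem:comm}(a).

A family as in (ii) defines a further extension, over which there is an invariant line. In $V$ this contradicts (i). In $\End V/\cC$, let $L\subset\End V$ be the preimage of the line. For each $b$, the orthogonal complement of $\cC$ in $L$ is a common real eigenline of $\operatorname{ad}\theta_1$ and $\operatorname{ad}\theta_2$. Both eigenvalues vanish, because $(\theta_1+\sqrt{-1}\,\theta_2)^2=0$. So $L$ commutes with all $\theta_i(b)$, and $L\subset\cC$, a contradiction.

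The image of a map from $I$ is isometric, so its projectivization carries the round measure. Thus (iii) follows from (ii) and transposition.
\end{proof}

\subsection{Non-concentration of stable spaces}\label{ssec:stable}

Let $\mu_0$ be uniform on a finite symmetric generating set of $\Gamma$. Let $\bg=(\gamma_1,\gamma_2,\dots)$ be independent with law $\mu_0$, and put $\gamma^{(n)}=\gamma_n\cdots\gamma_1$. Let $V^s(x,\bg)\subset V_x$ consist of the vectors whose $g_o$-norm decays exponentially under $\gamma^{(n)}$.

\begin{proposition}[Non-concentration]\label{prop:nonconc}
For a.e.\ $x$, every hyperplane of $V_x$ contains $V^s(x,\bg)$ with probability zero.
\end{proposition}

\begin{proof}
By \cite[Thm.~III.1.2]{Kif} there are invariant subbundles $0\ne L_k\subset\dots\subset L_0=V$ and numbers $\beta_k<\dots<\beta_0$ such that, for a.e.\ $x$, each vector of $L_i\setminus L_{i+1}$ almost surely has exponent $\beta_i$. The bundle $L_k$ is symplectic by Proposition~\ref{prop:semi}(i). If $\beta_k\le0$, all its exponents therefore vanish. Ledrappier's invariance principle \cite{Led} then gives an equivariant family of probability measures on its projectivization, contrary to (ii).

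So each nonzero $v$ almost surely grows exponentially. By symplectic duality of the Oseledets filtration, this means that $\omega(v,\cdot)$ does not vanish on $V^s$.
\end{proof}

\section{The analytic hull of a measure}\label{sec:hull}

\subsection{Reduction to framed spaces}

Let $Y$ be an analytic $\Gamma$-manifold with an ergodic invariant probability measure $\nu$. Call $(Y,\nu)$ \emph{reduced} if each component has positive measure and each locally closed analytic submanifold of positive codimension is null. Call a closed set \emph{thin} if it is locally contained in proper analytic subsets.

In a reduced space thin sets are null, and an analytic identity that holds a.e.\ holds everywhere. The space stays reduced if we delete an invariant thin set and then the null components.

\begin{lemma}[Analytic hull]\label{lem:hull}
An ergodic invariant probability measure on an analytic $\Gamma$-manifold is the image of a reduced space under an equivariant analytic immersion that is injective outside a null set.
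\end{lemma}

\begin{proof}
Take a locally closed analytic submanifold $N$ of positive measure and of least possible dimension $n$. The germs of $n$-dimensional analytic submanifolds form a space that is locally an analytic $n$-manifold. It is Hausdorff by analytic continuation. Let $Y$ be the open subset consisting of the germs of the $\gamma N$.

The points where two translates of $N$ meet with different germs lie in countably many submanifolds of smaller dimension. So, by ergodicity, almost every point has exactly one lift to $Y$. Lift the measure and delete the null components.
\end{proof}

\begin{definition}[Framed spaces]
A reduced space $(Y,\nu)$ is \emph{framed} if it has an invariant analytic splitting $TY=V\oplus F$ such that $V$ is a Hodge bundle whose Forni subspace vanishes outside a thin set, and $F$ has a frame of invariant analytic vector fields $X_1,\dots,X_f$. We write $m$ for the invariant volume defined by $\omega$ and this frame.
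\end{definition}

\begin{theorem}[Framed case]\label{thm:framed}
On a framed space, $\nu$ is a constant multiple of $m$.
\end{theorem}

The proof occupies \S\S\ref{ssec:transverse}--\ref{sec:density}. We first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $Y$ from Lemma~\ref{lem:hull}. Delete a thin set so that all the bundles involved have constant rank. Proposition~\ref{prop:semi}(i) gives the splitting $TY=V\oplus F$ almost everywhere, hence everywhere. The Frobenius tensor $\bigwedge^2F\to V$ vanishes by Proposition~\ref{prop:semi}(iii), so $F$ is integrable.

For sections $v$ of $V$ and $X$ of $F$, let $\nabla_vX$ be the $F$-component of $[v,X]$. This partial connection preserves the metric of $F$, because the derivative of the metric is an equivariant map $V\to\operatorname{Sym}^2F^*$. It therefore lifts $V$ to the orthonormal frame bundle $\widehat Y$ of $F$. The preimage $\widehat F$ of $F$ is a complement to this lift. It has an invariant frame, given by the Levi-Civita connection of the leaves.

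Lift $\nu$ to an ergodic measure on $\widehat Y$, and let $Y'$ be its analytic hull. By Proposition~\ref{prop:semi}(i), $TY'$ splits along $V\oplus\widehat F$. By ergodicity $TY'\cap\widehat F$ is constant in the invariant frame. So $Y'$ is framed, and its measure is a smooth volume by Theorem~\ref{thm:framed}.

Since $Y$ is reduced, $Y'\to Y$ is a submersion outside a thin set. Replace $Y$ by the image of this submersion, which is open and invariant. Then $\nu$ is equivalent to the volume of $g_b$. That volume is the product of the symplectic volume of $V$ and the volume of $F$, so it is invariant and independent of $b$. By ergodicity the density of $\nu$ is constant.
\end{proof}

\subsection{The transverse measure}\label{ssec:transverse}

From now until the end of \S\ref{sec:density}, $(Y,\nu)$ is framed. By Proposition~\ref{prop:semi} and ergodicity, every invariant analytic vector field is a constant combination of the $X_i$. So the $X_i$ span a Lie algebra $\mathfrak f$, and $F$ is integrable. The functions $\dv X_i$ are constant. Also
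\begin{equation}\label{eq:XV}
[X_i,V]\subset V,
\end{equation}
because the $F$-component of this bracket is an equivariant map $V\to F$.

Let $d$ be the rank of $V$. If $d=0$, go directly to \S\ref{ssec:dirichlet}. Outside a thin set, the Forni subspace vanishes and $\cC$ is an analytic bundle. Cover this open set by countably many analytic foliation boxes $\pi_i\colon U_i\to T_i$ for $F$, and partition it into Borel sets $Y_i\Subset U_i$. Realize the $T_i$ as disjoint open subsets of a ball in $\R^d$. Put
\[
\pi=\pi_i\ \text{ on }Y_i,\qquad\lambda=\pi_*\nu,
\]
and identify $V_x$ with $\R^d$ by $D\pi$. Each $\gamma$ induces a germ of analytic diffeomorphism $\varphi_{\gamma,x}$ from $\pi x$ to $\pi\gamma x$. There is a countable partition of $Y$, depending on $\gamma$, on each piece of which these are germs of a single map $\varphi$.

The Lie derivative along $F$ defines an equivariant map $F\otimes\cC\to\End V/\cC$, which vanishes by Proposition~\ref{prop:semi}(iii). So $\cC$ descends to an analytic bundle of algebras $\cC(z)$ on $\bigcup T_i$. Let
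\[
\cG=\{(z,E): E\text{ is the image of an idempotent of }\cC(z)\}.
\]
Equivalently, $E$ is invariant under all $J_b(x)$, for any $x$ above $z$. The germs $\varphi_{\gamma,x}$ preserve $\cG$.

The set $\cG$ is an analytic submanifold of the Grassmann bundle. Indeed, by the Riesz projection an idempotent extends to an analytic field of idempotents $P(z)$, and the nearby points of $\cG$ are the graphs of the maps in $(1-P)\cC P$.

\section{Flatness of tangent measures}\label{sec:tangent}

\subsection{The blow-up space}\label{ssec:blowup}

Choose $x$ with law $\nu$ and $u$ uniformly in $[0,n]$, and put $r=e^{-u}$. Let $\cQ$ be a uniformly random translate of the grid of cubes of side $r$ in $\R^d$. Let $(\Omega,\PP)$ be the ultraproduct of these probability spaces as $n\to\infty$, with its Loeb measure; see \cite{AFHL} for this construction and its Fubini theorem. The group $\Gamma$ acts on $\xi=(x,u,\cQ)$ through $x$, and preserves $\PP$.

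We write $\st$ for the standard part, that is, the limit along the ultrafilter. The symbols $O(\cdot)$ and $o(\cdot)$ denote finite and infinitesimal multiples. Almost surely $r$ is infinitesimal. The map $\xi\mapsto\bar x=\st x$ makes $\Omega$ an extension of $(Y,\nu)$.

Put $z=\pi x$, let $Q\in\cQ$ be the cube containing $z$, and let $\lambda_Q$ be the normalized restriction of $\lambda$ to $Q$. The \emph{tangent measure} $\eta=\eta(\xi)$ is the standard part of the image of $\lambda/\lambda(B(z,r))$ under $y\mapsto(y-z)/r$.

\begin{lemma}[Basic properties]\label{lem:basic}\leavevmode
\begin{itemize}
\item[(i)] Almost surely $0\in\supp\eta$, and $\EE\,\eta(B(0,L))\le CL^d$ for $L\ge1$. The law of $(\bar x,\eta)$, with $\eta$ taken up to scalars, is invariant under dilations.
\item[(ii)] Almost surely, on each ball $B(z,Lr)$ with $L$ finite, $\varphi_{\gamma,x}$ takes $\lambda$ to a constant multiple of $\lambda$, with relative error $o(1)$ in total variation. In particular $\eta(\gamma\xi)$ is a multiple of $(D\gamma)_*\eta(\xi)$.
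\item[(iii)] \emph{(Resampling.)} Given $(\bar x,u,\cQ,Q)$, the point $z$ has law $\lambda_Q$.
\end{itemize}
\end{lemma}

\begin{proof}
Covering $B(y,Lr)$ by balls of radius $r/2$ gives
\begin{equation}\label{eq:cover}
\int_{B(y,Lr)}\frac{d\lambda(z)}{\lambda(B(z,r))}\le CL^d .
\end{equation}
Integrating in $y$, at the scales $r$ and $r/L$, proves the first sentence of (i). A finite shift of $u$ preserves $\PP$, which proves the second.

For a Borel set $Y'\subset Y$, write $\pi_*(\nu|_{Y'})=\rho\lambda$. By the differentiation theorem, for a.e.\ $x\in Y'$ the point $\pi x$ is a Lebesgue point of $\rho$ with $\rho(\pi x)>0$. Apply this to a piece $Y'$ on which $\varphi$ is fixed, and to $\gamma Y'$. Since $\varphi_*\pi_*(\nu|_{Y'})=\pi_*(\nu|_{\gamma Y'})$, we get (ii). Finally, the averages of $\rho$ over the cubes of $\cQ$ converge to $\rho$ in $L^1(\lambda)$ as $r\to0$. As $Y'$ is arbitrary, this is (iii).
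\end{proof}

\begin{theorem}[Flat tangent measures]\label{thm:flat}
Almost surely $\eta$ is Lebesgue measure on a subspace $E=E(\xi)$ of $V_{\bar x}$ which is invariant under all $J_b$.
\end{theorem}

\subsection{Gaussian observations}\label{ssec:gauss}

Let $A$ be a positive quadratic form on $\R^d$, and let $Z$ be an independent Gaussian vector with covariance $A^{-1}$. Let $C_A$ be the covariance of the probability measure proportional to $e^{-A(v-Z)/2}\,d\eta(v)$. Write $\EE_x$ for expectation given $\bar x=x$, and put
\[
I_x(A)=-\EE_x\log\int e^{-A(v-Z)/2}\,d\eta(v).
\]

\begin{lemma}[Gaussian identities]\label{lem:gauss}
For a.e.\ $x$ we have $0\le\EE_xC_A\le A^{-1}$ and
\[
dI_x=\tfrac12\tr(\EE_xC_A\,dA),\qquad d\,\EE_xC_A=-\EE_x[C_A\,dA\,C_A].
\]
Moreover $c=C_AA$ satisfies $\EE_xc^2=\EE_xc$.
\end{lemma}

\begin{proof}
Observe a bounded random vector through additive Gaussian noise of covariance $A^{-1}$, and let $C$ be its covariance given the observation. The two displayed formulas are then the standard ones for the mutual information and for $\EE C$; see \cite{PP}. The moments of $C$ are bounded by those of the noise, and $\EE C\le A^{-1}$.

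Apply this to the normalized measure $\pi_*(\nu|_{Y'})$ and the forms $r^{-2}A$, and average over $u$. By Lemma~\ref{lem:basic} and its proof, the conditional law, seen from $z$ at scale $r$, has as standard part the measure that defines $C_A$. The moment bounds and \eqref{eq:cover} give uniform integrability. Since $Y'$ is arbitrary, the formulas hold given $\bar x$. We get them first in integrated form along rational segments, and then everywhere by continuity.

Dilation invariance gives $\EE_xC_{tA}=t^{-1}\EE_xC_A$. Differentiating at $t=1$ proves the last claim.
\end{proof}

Take $A=g_b(x)$, so that $c$ is $g_b$-self-adjoint. The one-form
\[
\beta_x=2\,d_bI_x(g_b)=\sum_i\EE_x\tr(c\,\theta_i)\,db_i
\]
is bounded and equivariant. By Lemma~\ref{lem:gauss}, $\partial_i\EE_xc=\EE_x[c\theta_i-c\theta_ic]$. Using \eqref{eq:structure} and $\EE_xc=\EE_xc^2$, we obtain
\begin{equation}\label{eq:subharmonic}
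\dv\beta_x=\sum_i\EE_x\tr\bigl(c^2\theta_i^2-c\theta_ic\theta_i\bigr)=\frac12\sum_i\EE_x\|[c,\theta_i]\|^2\ \ge0 .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:flat}}

Fix $b$ in a countable dense set. By Lemma~\ref{lem:flux} and \eqref{eq:subharmonic}, almost surely $c$ commutes with $\theta_1$ and $\theta_2$ for almost every $Z$, hence for every $Z$. As a function of $Z$, the endomorphism $c$ is the Hessian of
\[
\Lambda(Z)=\log\int e^{g_b(Z,v)-g_b(v,v)/2}\,d\eta(v).
\]
It preserves $R_b$ and $R_b^\perp$. By Lemma~\ref{lem:comm}(b), applied to the third derivative of $\Lambda$, it is constant on $R_b$. So $\Lambda$ is the sum of a quadratic polynomial on $R_b$ and a function on $R_b^\perp$.

By uniqueness of the Laplace transform, $\eta$ is a product measure on $R_b\oplus R_b^\perp$. Its first factor has density $e^q$ on an affine subspace $L_b\subset R_b$, where $\deg q\le2$. The subspace $L_b$ is linear because $0\in\supp\eta$. The law of $q$ modulo constants is invariant under dilations, so $q$ is constant.

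Let $E$ be the largest subspace whose translations preserve $\eta$, and let $E'\supset E$ be the span of $\supp\eta$. We have shown that $E'\cap R_b\subset L_b\subset E$. Both $E$ and $E'$ are invariant subbundles over $\Omega$, so by Proposition~\ref{prop:semi}(i) they are preserved by all $J_b$ and $\theta_i(b)$. Hence $\theta_1(b)$ maps $E'\cap E^\perp$ into $E'\cap E^\perp\cap R_b=0$. Since the Forni subspace vanishes, $E'=E$. \qed

\section{From tangent planes to analytic submanifolds}\label{sec:sheets}

This section uses that $Y$ is reduced to prove the following.

\begin{theorem}[Full tangent planes]\label{thm:full}
Almost surely $E=V$.
\end{theorem}

Suppose not, and replace $\Omega$ by an invariant event $\{\dim E=e\}$ of positive probability, where $0\le e<d$. Let $W\cong V/E$ be the symplectic complement of $E$. Let $\cA\subset\Hom(E,W)$ consist of the maps commuting with all $J_b$. Brackets denote classes in $\Hom(E,W)/\cA$, which is a subbundle of $\End V/\cC$.

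\subsection{Step 1 (the best approximate solution)}

Cover the $e$-planes in $\cG$ by the interiors of countably many \emph{charts}. A chart consists of linear coordinates $(t,w)\in\R^e\times\R^{d-e}$, a compact set $\cK$ of $1$-jets $p=(t,w,a)$ of graphs $w=s(t)$, and an analytic map $\Phi$ near $\cK$ which is submersive in $a$ and has zero set $\cG$.

Choose, as a Borel function of $(\st z,E)$, a chart containing this point in its interior. Identify the $t$-space with $E$ and the $w$-space with $W$. Using $\partial_a\Phi$, identify the target of $\Phi$ with $\Hom(E,W)/\cA$. Put $\tau=(t-t(z))/r$.

\begin{definition}[Sheets]
Let $0<\delta=o(r)$. A \emph{$\delta$-sheet} is an internal smooth graph $w=s(t)$, defined for all finite $\tau$, such that:
\begin{itemize}
\item it passes within $o(r)$ of $z$, and its tangent planes are infinitely close to $E$;
\item the function $(r/\delta)\,\Phi(t,s,ds)$ and all its $\tau$-derivatives are finite.
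\end{itemize}
The standard part of this function is the \emph{defect} $\alpha\colon E\to\Hom(E,W)/\cA$.
\end{definition}

In Appendix~\ref{app:sheets} we attach to each $p=(t_p,w_p,a_p)\in\cK$ an analytic graph $s_p$ with $1$-jet $p$. It is defined on a ball of fixed radius and depends analytically on $p$. Put
\[
\epsilon(p)=r\sup_{|t-t_p|\le r}|\Phi(t,s_p,ds_p)|.
\]
The next lemma is also proved there.

\begin{lemma}[Properties of sheets]\label{lem:sheets}\leavevmode
\begin{itemize}
\item[(a)] Let $p$ be infinitely close to $(z,E)$, with base point within $O(r)$ of $z$ and within $o(r)$ of $z+E$. If $\epsilon(p)\le\delta$, then $s_p$ is a $\delta$-sheet with polynomial defect.
\item[(b)] If $p$ is the $1$-jet of a $\delta$-sheet $s$ at a finite $\tau$, then $s-s_p=O(\delta)$ and $\epsilon(p)=O(\delta)$.
\item[(c)] Let $s,s'$ be $\delta$-sheets with defects $\alpha,\alpha'$. Suppose that $s'-s=O(\delta)$ at a set of points whose standard parts affinely span $E$. Then $\psi=\st\,(s'-s)/\delta$ is smooth on $E$, and $[d\psi]=\alpha'-\alpha$.
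\item[(d)] The map $\varphi_{\gamma,x}$ takes $\delta$-sheets at $\xi$ to $\delta$-sheets at $\gamma\xi$. Defects transform by $D\gamma$. So does the vertical displacement of a point from the sheet, with relative error $o(1)$.
\end{itemize}
\end{lemma}

Let $t_Q$ be the $t$-coordinate of the center of $Q$. Define $\delta=\delta(\xi)$ to be the least number for which some $p\in\cK$ with $t_p=t_Q$ satisfies
\begin{equation}\label{eq:delta}
\epsilon(p)\le\delta,\qquad\lambda_Q\{|w-s_p(t)|\le\delta\}\ge\tfrac12 .
\end{equation}
The minimum exists by compactness. Choose a minimizer measurably and put $s=s_p$.

Theorem~\ref{thm:flat} gives $\delta=o(r)$ and shows that $p$ satisfies the hypotheses of Lemma~\ref{lem:sheets}(a). Also $\delta>0$. Otherwise $\lambda$ would give positive mass to an analytic submanifold of dimension $e<d$, and $Y$ would not be reduced. So $s$ is a $\delta$-sheet, with polynomial defect $\alpha$. We will contradict the minimality of $\delta$.

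Define the \emph{deviation} of a point $y$ by
\[
f(y)=\bigl(w(y)-s(t(y))\bigr)/\delta,
\]
and let $G\subset\Omega$ be the event that $f(z)$ is finite. Let $\overline W=W\sqcup\mathbf P(W)$ be the projective compactification. The standard part of $(\tau,f)$ maps the normalized measure $\lambda$ to a measure $d\tau\,\sigma_\tau$ on $E\times\overline W$, where each $\sigma_\tau$ is a probability measure.

Let $D\subset E$ be the intersection of $E$ with the interior of the standard part of $(Q-z)/r$. It is a convex neighborhood of $0$, because the grid is random. Up to the choice of origin, the objects $E,\delta,s,D,\sigma$ depend only on the cube and not on $z$. By resampling, the position and deviation of $z$ have law $d\tau\,\sigma_\tau/|D|$ on $D\times\overline W$. In particular $0$ is almost surely a Lebesgue point of $\tau\mapsto\sigma_\tau$.

\subsection{Step 2 (comparing sheets along an orbit)}

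Primes will denote the objects at $\gamma\xi$, pulled back by $\varphi_{\gamma,x}$ and $D\gamma$.

\begin{lemma}[Comparison]\label{lem:compare}
Almost surely the following holds. Suppose that $\xi,\gamma\xi\in G$ and $\kappa=\delta(\gamma\xi)/\delta(\xi)\le1$. Then there is a smooth $\psi\colon E\to W$ such that, for finite $\tau$,
\[
f=\kappa f'+\psi(\tau)+o(1+\kappa|f'|),\qquad[d\psi]=(\st\kappa)\,\alpha'-\alpha .
\]
\end{lemma}

\begin{proof}
Given $Q$, there are only countably many possibilities for the map $\varphi$, for the cube containing $\varphi(z)$, and for the chart used there. Each determines a set
\[
\{y\in Q: f(y)\text{ and }f'(y)\text{ are finite}\}.
\]
By resampling, $z$ almost surely avoids those of these sets that are $\lambda_Q$-null. So the two sheets are $O(\delta)$ apart above a set of positive Lebesgue measure in $E$. Now apply Lemma~\ref{lem:sheets}(c) and (d).
\end{proof}

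The ratio $\kappa$ may be infinitesimal. The next three steps are arranged so that this does no harm.

\subsection{Step 3 (the deviation is a function)}

For $\xi\in G$, restrict $\sigma_0$ to $\overline W\setminus\{\st f(z)\}$ and project it from the point $\st f(z)$ to $\mathbf P(W)$. Call the resulting measure $\varrho(\xi)$. Put $\varrho=0$ outside $G$.

In the situation of Lemma~\ref{lem:compare} we claim that $\varrho\le\varrho'$. If $\st\kappa>0$, then $\sigma_0$ and $\sigma_0'$ differ by a homothety taking $\st f'(z)$ to $\st f(z)$, so $\varrho=\varrho'$. If $\st\kappa=0$, then $\st f(z)=\psi(0)$. Take a weak limit of the joint laws of $(\st f,\st f')$ over shrinking balls around $\tau=0$. It is a coupling of $\sigma_0$ and $\sigma_0'$, carried by the closed set
\[
\{w=\psi(0)\}\cup\{w'\in\mathbf P(W)\text{ is the direction from }\psi(0)\text{ to }w\}.
\]
This proves the claim.

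So the measures $(D\gamma)^{-1}_*\varrho(\gamma\xi)$, $\gamma\in\Gamma$, are totally ordered. Their supremum is an equivariant family of measures of mass at most one on $\mathbf P(W)\subset\mathbf P(V)$. It vanishes by Proposition~\ref{prop:semi}(ii). Hence on $G$ the measure $\sigma_0$ is the Dirac mass at $\st f(z)$.

Let $D_0\subset D$ be the set of Lebesgue points $\tau$ at which $\sigma_\tau$ is a Dirac mass at a finite point, and call that point $\bar f(\tau)$. By resampling and \eqref{eq:delta}, we have $|D_0|\ge|D|/2$, and $G=\{0\in D_0\}$ up to a null set.

\subsection{Step 4 (stable directions)}

Let $\bg$ be the random walk of \S\ref{ssec:stable}, independent of $\xi$, and put $\xi_n=\gamma^{(n)}\xi$. Reversibility replaces any bound on $\delta(\xi_n)/\delta(\xi)$, as follows.

\begin{lemma}[Reversibility]\label{lem:reverse}
Let $R$ be an event depending on $(\xi,\bg)$, on which $\xi\in G$. Then
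\[
\liminf_{n\text{ even}}\ \PP\bigl(R,\ \xi_n\in G,\ \delta(\xi_n)\le\delta(\xi)\bigr)\ge\tfrac12\PP(R)^2 .
\]
\end{lemma}

\begin{proof}
By approximation we may assume that $R$ depends only on $\xi,\gamma_1,\dots,\gamma_k$. Let $R_n$ be the event that the reversed path $(\xi_n,\gamma_n^{-1},\dots,\gamma_1^{-1})$ lies in $R$. Let $P$ be the Markov operator on $L^2(\Omega)$, which is self-adjoint, and put $\chi(\xi_k)=\PP(R\mid\xi_k)$. For even $n\ge2k$,
\[
\PP(R\cap R_n)=\langle\chi,P^{n-2k}\chi\rangle=\|P^{n/2-k}\chi\|^2\ge\PP(R)^2 .
\]
Reversal preserves the measure and the event $R\cap R_n$, and it exchanges $\delta(\xi)$ and $\delta(\xi_n)$.
\end{proof}

Let $E^s(\bg)$ be the projection of $V^s(\bar x,\bg)$ to $E$. Let $W^{*s}(\bg)$ consist of the covectors $\omega(v,\cdot)|_W$ with $v\in V^s(\bar x,\bg)$. Choose $h\in E^s$ and $\zeta\in W^{*s}$ as measurable functions of $(\bar x,E,\bg)$. Their images $h_n,\zeta_n$ under $\gamma^{(n)}$ tend to zero. Since $\cA$ is isometric, it follows that $\zeta(\cA h)=0$. We can therefore define
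\[
\mathcal D_\xi(h,\zeta)=\zeta\Bigl(\bar f(h)-\bar f(0)+\int_0^1\alpha(sh)h\,ds\Bigr)
\]
if $0,h\in D_0$. Otherwise we put $\mathcal D_\xi(h,\zeta)=\infty$.

\begin{lemma}[Vanishing along stable directions]\label{lem:vanish}
Almost surely, if $\xi\in G$ and $h\in D$, then $\mathcal D_\xi(h,\zeta)=0$.
\end{lemma}

\begin{proof}
For fixed $\bg$, the point $\xi_n$ has law $\PP$, and $h_n,\zeta_n$ are functions of $(\bar x,E)(\xi_n)$. So resampling applies at $\xi_n$ with $h_n,\zeta_n$ held fixed. Translations act continuously in measure on $\bar f$ and on $1_{D_0}$. Hence $\mathcal D_{\xi_n}(h_n,\zeta_n)\to0$ in probability on the events $\{\xi_n\in G\}$.

Suppose that $\xi,\xi_n\in G$, $h\in D$ and $\delta(\xi_n)\le\delta(\xi)$. If $\mathcal D_{\xi_n}(h_n,\zeta_n)$ is finite, Lemma~\ref{lem:compare} gives $h\in D_0$ and
\[
\mathcal D_\xi(h,\zeta)=(\st\kappa)\,\mathcal D_{\xi_n}(h_n,\zeta_n),\qquad\kappa\le1 .
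\]
Let $R$ be the event that the lemma fails. We have shown that the probability in Lemma~\ref{lem:reverse} tends to zero, so $\PP(R)=0$.
\end{proof}

\subsection{Step 5 (improving the sheet)}

Apply Lemma~\ref{lem:vanish} to a countable dense family of choices of $(h,\zeta)$, resample, and use continuity of translations. For a.e.\ $\bg$, for all $h\in E^s(\bg)$ and $\zeta\in W^{*s}(\bg)$, and for a.e.\ $\tau\in D_0\cap(D-h)$, we get
\begin{equation}\label{eq:differences}
\tau+h\in D_0,\qquad\zeta\bigl(\Delta_h\bar f(\tau)\bigr)=-\int_0^1\zeta\bigl(\alpha(\tau+sh)h\bigr)\,ds .
\end{equation}
Here $\Delta_h$ is the difference operator. By Proposition~\ref{prop:nonconc} the spaces $E^s(\bg)$ span $E$. Hence $D_0$ has full measure in $D$, and $G$ has full measure.

We claim that $\bar f$ is a polynomial. Put $l=d-e$ and $N=\deg\alpha$. Take independent sequences $\bg_{ij}$, for $i\le l$ and $j\le e$. By Proposition~\ref{prop:nonconc}, almost surely:
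\begin{itemize}
\item $\sum_jE^s(\bg_{ij})=E$ for each $i$;
\item for any $j_1,\dots,j_l$, there are $\zeta_i\in W^{*s}(\bg_{ij_i})$ forming a basis of $W^*$.
\end{itemize}
Work on a compact convex subset of $D$. By \eqref{eq:differences} and the second property, $\Delta_{h_1}\cdots\Delta_{h_l}\bar f$ is a polynomial of degree at most $N$ whenever the $h_i\in E^s(\bg_{ij_i})$ are small. By the first property this holds for all small $h_i\in E$. Hence $\Delta_h^{l+N+1}\bar f=0$ a.e., for all small $h$.

This relation expresses $\bar f(\tau)$ through the values $\bar f(\tau+jh)$ with $j\ge1$. We can choose $h$ so that all these points lie in a fixed large set on which $\bar f$ is bounded. So $\bar f$ is locally bounded, and $\partial_h^{l+N+1}\bar f=0$ as a distribution. The claim follows.

Now put $T(\xi)=[d\bar f](0)+\alpha(0)$. In the situation of Lemma~\ref{lem:compare} we have $T=(\st\kappa)T'$. So the nonzero vectors among the $(D\gamma)^{-1}T(\gamma\xi)$ span a single line in $\End V/\cC$, and this line is equivariant. By Proposition~\ref{prop:semi}(ii), $T=0$ almost surely. By resampling, the polynomial $[d\bar f]+\alpha$ vanishes identically.

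Consider $s_1=s+\delta\bar f(\tau)$. It is a $\delta$-sheet with zero defect. By countable saturation it is a $\delta_1$-sheet for some $\delta_1=o(\delta)$. By the definition of $\bar f$, we may also assume that at least half of $\lambda_Q$ lies within $\delta_1$ of it. By Lemma~\ref{lem:sheets}(b), its $1$-jet at $t_Q$ satisfies \eqref{eq:delta} with $O(\delta_1)$ in place of $\delta$. This contradicts the minimality of $\delta$ and proves Theorem~\ref{thm:full}. \qed

\section{The density}\label{sec:density}

\subsection{Transverse absolute continuity}

\begin{proposition}[Absolute continuity]\label{prop:ac}
The measure $\lambda$ is absolutely continuous.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:full} there are radii $r_n\to0$ at which the blow-ups of $\lambda$ converge in probability to Lebesgue measure. Let $k_n$ be a fixed smooth compactly supported probability density, rescaled to size $r_n$.

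Suppose that $\varphi_*(\rho\lambda)=\rho'\lambda$, where $\rho,\rho'\ge0$ are bounded and $\varphi$ is a diffeomorphism near $\supp(\rho\lambda)$. Put $p_n=(\rho\lambda)*k_n$ and $p_n'=\varphi^{-1}_*((\rho'\lambda)*k_n)$. Each is a smoothing of $\rho\lambda$ by probability kernels at scale $r_n$. Since the blow-ups tend to Lebesgue measure, $p_n'/p_n\to1$ in $p_n$-measure. The total masses agree, so
\begin{equation}\label{eq:L1}
\|p_n-p_n'\|_{L^1}\to0 .
\end{equation}

Pass to a subsequence along which $f_n=(\lambda*k_n)^{1/2}$ has a weak limit $f_\infty$ in $L^2$, and $f_n-f_\infty$ has a microlocal defect measure $\mathfrak m$ \cite{Ger,Tar}. This is a measure on the cosphere bundle of $\R^d$, natural under diffeomorphisms. Its projection to $\R^d$ is $\lambda-f_\infty^2\,dy$. So we can write $\mathfrak m=\int\mathfrak m_z\,d\lambda(z)$.

Replacing $\lambda$ by $\rho\lambda$ replaces $\mathfrak m$ by $\rho\mathfrak m$. This is clear for continuous $\rho$. It follows for bounded $\rho$ by approximation in $L^1(\lambda)$, since $\|\sqrt p-\sqrt{p'}\|_{L^2}^2\le\|p-p'\|_{L^1}$. The same inequality and \eqref{eq:L1} give $\varphi_*(\rho\mathfrak m)=\rho'\mathfrak m$.

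Hence $x\mapsto\mathfrak m_{\pi x}$ defines an equivariant family of finite measures on $\mathbf P(V^*)$. It vanishes by Proposition~\ref{prop:semi}(ii), and so $\lambda=f_\infty^2\,dy$.
\end{proof}

\subsection{Constancy along $V$}\label{ssec:dirichlet}

\begin{proposition}[Constancy along $V$]\label{prop:V}
The distribution $\nu/m$ is annihilated by every section of $V$. If $F=0$, there are moreover $\chi_n\in C_c^\infty(Y)$ with $\chi_n\to1$ and $d\chi_n\to0$ in $L^2(m)$.
\end{proposition}

\begin{proof}
For $h\in C_c^\infty(Y)$, define a section $H_h$ of $V$ by $\omega(H_h,\cdot)=dh|_V$. By antisymmetry of $\omega$, the operator $h\mapsto\dv H_h$ is a vector field. It is invariant, so it lies in $\mathfrak f$. Put
\[
q(h)=C_0\sum_{|I|\le f+1}\int|X^Ih|^2\,dm+\int h^2\,d\nu,
\]
where the $X^I$ are the words in the $X_i$, including the empty word. If $C_0$ is large, integration by parts gives
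\begin{equation}\label{eq:isotropy}
4\Bigl|\int\omega(H_h,H_k)\,dm\Bigr|\le q(h)+q(k).
\end{equation}

Let $\mathcal H$ be the completion of $C_c^\infty(Y)$ for the equivalent quadratic forms
\[
a_b(h)=\int g_b(H_h,H_h)\,dm+q(h).
\]
An element of $\mathcal H$ has an image in $L^2(m)$, which determines its derivatives, and an image in $L^2(\nu)$. Define $h_b\in\mathcal H$ by $a_b(h_b,k)=\int k\,d\nu$ for all $k$. The function
\[
U(b)=a_b(h_b)=\int h_b\,d\nu\in(0,1]
\]
is smooth and $\Gamma$-invariant, and it has bounded gradient.

Put $v=\theta_1H_{h_b}$ and $k_i=-\partial_ih_b$, and use the $L^2(m)$ inner product given by $g_b$. Differentiating the equation for $h_b$ gives $a_b(k_i,k)=\langle\theta_iH_{h_b},H_k\rangle$. By \eqref{eq:structure} we have $(\partial_1^2+\partial_2^2)g_b=2g_b\theta_1^2$. Therefore
\[
(\partial_1^2+\partial_2^2)U=2S-2\|v\|^2,\qquad S=a_b(k_1)+a_b(k_2)=\langle v,H_{k_1}-JH_{k_2}\rangle .
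\]
Write $q_*=q(k_1)+q(k_2)$. By \eqref{eq:isotropy}, $\|H_{k_1}-JH_{k_2}\|^2\le S-q_*/2$. Hence $2S\le\|v\|^2+S-q_*/2$, that is,
\[
(\partial_1^2+\partial_2^2)U\le-q_*\le0 .
\]
By Lemma~\ref{lem:flux} the Laplacian vanishes. So $q_*=0$, which forces $k_i=0$, then $S=0$, and then $v=0$. Thus $h=h_b$ does not depend on $b$, and so it is $\Gamma$-invariant. Also $H_h$ lies in the Forni subspace, so $H_h=0$.

By ergodicity, the image of $h$ in $L^2(\nu)$ is the constant $U$. The equation for $h$ becomes
\begin{equation}\label{eq:EL}
(1-U)\,\nu=C_0\sum_I\bigl((X^I)^*X^Ih\bigr)\,m .
\end{equation}

We claim that $U<1$. Otherwise $a_b(h)=1=\int h^2\,d\nu$, so $h$ vanishes in $L^2(m)$. Then there are $h_n\in C_c^\infty(Y)$ with $h_n\to1$ in $L^2(\nu)$ and $X^Ih_n\to0$ in $L^2(m)$ for $|I|\le f+1$. By the Sobolev inequality on plaques, a subsequence tends to zero at every point of Lebesgue-almost every plaque. By Proposition~\ref{prop:ac} it tends to zero $\nu$-a.e., a contradiction.

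By \eqref{eq:XV}, the $X_i$ and their adjoints preserve the space of distributions annihilated by $V$. So the first assertion follows from \eqref{eq:EL}. If $F=0$, then $\nu/m$ is locally constant, hence constant by ergodicity. By \eqref{eq:EL}, $h$ is a nonzero constant in $L^2(m)$, which gives the second assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:framed}}

For $X\in\mathfrak f$ let $e^X$ be its time-one map. The set of points where $e^X$ is defined for all $|X|\le\varepsilon$ is open and invariant. By ergodicity it has full measure if $\varepsilon$ is small. The small $X$ with $(e^X)_*\nu=\nu$ form a closed local subgroup. By Cartan's theorem it agrees near $0$ with a subalgebra $\mathfrak h\subset\mathfrak f$.

Call a point $x$ of this open set \emph{generic} if $\frac1n\sum_{k<n}\mu_0^{*k}*\delta_x\to\nu$. Almost every point is generic. The maps $e^X$ commute with $\Gamma$. So if $x$ and $e^Xx$ are both generic, then $(e^X)_*\nu=\nu$. Thus, near a generic point $x$, all generic points of its plaque lie on $e^{\mathfrak h}x$.

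In a small foliation box, lift the transverse coordinate fields to $V$. Flowing along them in turn, starting from one plaque $L$, gives analytic coordinates $T\times L$. By Proposition~\ref{prop:V}, in these coordinates $\nu$ is equivalent to the product of Lebesgue measure on $T$ and a measure $\nu_L$ on $L$. Choose a box of positive measure. By Fubini, $\nu_L$ gives positive mass to an analytic submanifold of dimension $\dim\mathfrak h$. Since $Y$ is reduced, $\mathfrak h=\mathfrak f$.

So $\nu/m$ is annihilated by $V$ and by the operators $X_i+\dv X_i$. This system is elliptic, so $\nu/m$ is a smooth function. It is invariant, so by ergodicity it takes only one nonzero value. Every component of $Y$ has positive measure, so it is constant. \qed

\section{Algebraicity and orbit closures}

\subsection{Proof of Theorem~\ref{thm:alg}}

Fix $b$, and let $j\colon\fX\to\mathbb{CP}^N$ be a projective embedding of the moduli space. The derivative of $j$ on $M$ is bounded with respect to $g_b$. Indeed, the periods of a harmonic form are bounded by a multiple of its $L^2$-norm, uniformly in the orthogonal local system. Also, the classifying map to the moduli space is holomorphic on a neighborhood of the compact set $\Hom(\pi_1\Sigma,K)$ in $\Hom(\pi_1\Sigma,K_{\mathbb C})$, so it is Lipschitz on that set.

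The manifold $Y$ is $J_b$-complex and has finite volume. Hence $(j\iota)_*[Y]$ is a positive rectifiable current of finite mass, and its multiplicity is one. It is closed: with $\chi_n$ from Proposition~\ref{prop:V}, every smooth form $\phi$ satisfies
\[
\int_Y(j\iota)^*d\phi=-\lim_n\int_Yd\chi_n\wedge(j\iota)^*\phi=0 .
\]
By King's theorem \cite{King}, a closed positive rectifiable current is an analytic cycle. This one is algebraic by Chow's theorem. Its support is $j(\supp\nu)$, and $j\iota(Y)$ has full measure in it. \qed

\subsection{Proof of Theorem~\ref{thm:orbits}}

Let $\cZ$ be the orbit closure. Distances are taken in $g_o$. We follow the scheme of \cite{BQ,EMM}, using the discretization of Brownian motion due to Furstenberg and Lyons--Sullivan \cite{LS}; see \cite[\S2]{DeDu} for its moments.

The discretization is a probability measure $\mu$ of full support on $\Gamma$, for which $d(o,\gamma o)$ has an exponential moment. Write $\bar u(b)$ for the average of a function $u$ on the circle of a suitable fixed radius around $b$. By Dynkin's formula, every $C^2$ Lipschitz subharmonic function $u$ on $\DD$ satisfies
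\begin{equation}\label{eq:LS}
\sum_\gamma\mu(\gamma)\,\bar u(\gamma^{-1}o)-\bar u(o)=\int\Delta u\,d\mathsf G .
\end{equation}
Here $\mathsf G$ is a fixed positive measure whose support has interior.

\subsubsection{Step 1 (stationary measures are invariant)}

Let $\nu$ be a $\mu$-stationary probability measure on $\cZ$. It is quasi-invariant. Carry out \S\S\ref{ssec:blowup}--\ref{ssec:gauss} with $V=TM$, and with $\pi$ given by charts of $M$. Those subsections need only quasi-invariance, and $\PP$ is now stationary. By \eqref{eq:subharmonic}, $u_x(b)=I_x(g_b)$ is Lipschitz and subharmonic.

By stationarity, $\log\bigl(\nu(B(\gamma x,r))/\nu(B(x,r))\bigr)$ has mean zero under $\mu\otimes\nu$. Its positive part is uniformly integrable, by the argument for \eqref{eq:cover}. Let $B_b$ be the unit ball of $g_b$. Taking standard parts, Fatou's lemma gives
\[
\EE\log\frac{d\gamma^{-1}_*\nu}{d\nu}(\bar x)+\EE\log\frac{\eta(B_{\gamma^{-1}o})}{\eta(B_o)}\ge0 .
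\]
The function $\EE_x\log\eta(B_b)+\bar u_x(b)$ of $(b,x)$ is $\Gamma$-invariant and integrable in $x$. By stationarity, its increment from $o$ to $\gamma^{-1}o$ has mean zero. By \eqref{eq:LS}, the second term above is therefore at most zero. Jensen's inequality for the first term now shows that $\nu$ is invariant.

\subsubsection{Step 2 (compactness)}

Let $\nu$ be ergodic and invariant on $\cZ$. In Theorem~\ref{thm:main} we then have $F=0$. Enlarge $Y$ to its maximal analytic continuation in the space of germs of submanifolds. It remains framed, so $\nu$ is a multiple of $m$ on all of it by Theorem~\ref{thm:framed}. In particular $Y$ has finite volume and maps into $\cZ$.

Consider a plane over a point of $\cZ$ that is invariant under all $J_b$. Near it, invariance under finitely many suitable $J_b$ is an analytic equation $\Phi=0$, with $\ker\partial_a\Phi=\cA$ at the given plane. By \eqref{eq:prolong}, its solutions are among the graphs $s_p$. The set of such planes is compact. Hence each germ of $Y$ extends to a graph of fixed size and bounded geometry. Finite volume now implies that $Y$ is compact.

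\subsubsection{Step 3 (avoidance)}

Let $v\ne0$ be a tangent vector at a point of $\cZ$. By the computation in Proposition~\ref{prop:semi}, $\log g_b(v,v)$ has nonnegative analytic Laplacian, which vanishes only where $\theta_1v=0$. By \eqref{eq:LS} and compactness, the mean of $\log(\|\gamma v\|/\|v\|)$ under $\mu^{*n}$ grows linearly in $n$, uniformly in $v$. By the exponential moment, there is $s>0$ for which the mean of $(\|\gamma v\|/\|v\|)^{-s}$ tends to zero uniformly.

Let $N=\iota(Y)$ be as in Step~2, and put $\Upsilon=\max(1,d(\cdot,N)^{-s})$. Locally $N$ is a union of a bounded number of smooth branches, and its normal bundle is an invariant subbundle of $\iota^*TM$. Linearize along each branch and use dominated convergence. For large $n$ we obtain
\[
\int\Upsilon(\gamma y)\,d\mu^{*n}(\gamma)\le\tfrac12\Upsilon(y)+C_N\qquad(y\in\cZ\setminus N).
\]

So an invariant probability measure on $\cZ\setminus N$ satisfies $\int\Upsilon\le2C_N$. Hence there is $\varepsilon(N)>0$ such that every ergodic measure on $\cZ$ supported within $\varepsilon(N)$ of $N$ is supported in $N$. The Hausdorff metric is separable, so there are only countably many sets $N$. Each of them determines its measure.

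Finally, take a limit of the averages $\frac1n\sum_{k<n}\mu^{*k}*\delta_x$. By Step~1 it is invariant, so it is a countable combination of ergodic measures. Let $N$ be the support of one that has positive weight. If $x\notin N$, the inequality above would force the limit to give $N$ zero mass. So $x\in N\subset\cZ$, and therefore $N=\cZ$. \qed

\appendix
\section{Approximate solutions of a system of finite type}\label{app:sheets}

Fix a chart as in \S\ref{sec:sheets}. At a point of $\cG$, the kernel of $\partial_a\Phi$ consists of maps commuting with all $J_b$. By Lemma~\ref{lem:comm}(b), a symmetric bilinear map $S$ with every $S(\cdot,v)$ in this kernel takes values in the Forni subspace, so it is zero. Thus $S\mapsto\partial_a\Phi\circ S$ is injective on symmetric maps. After shrinking the charts, it has an analytic left inverse near $\cK$.

Differentiate $\rho(t)=\Phi(t,s,ds)$ and apply this left inverse. Every graph $s$ with $1$-jets near $\cK$ satisfies
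\begin{equation}\label{eq:prolong}
d^2s=\Psi(t,s,ds)+\Psi_1(t,s,ds)\,d\rho,
\end{equation}
where $\Psi$ and $\Psi_1$ are analytic and do not depend on $s$. For $p\in\cK$ and small $v$, solve
\[
\dot t=v,\qquad\dot w=av,\qquad\dot a=\Psi(t,w,a)v
\]
with initial value $p$. Define $s_p(t_p+v)$ to be the value of $w$ at time one.

\begin{proof}[Proof of Lemma~\ref{lem:sheets}]
(a) Expand $\Phi(t,s_p,ds_p)=\sum_k\Theta_k(p)(t-t_p)^k$. The ideal generated by the $\Theta_k$ is locally finitely generated. By division with bounds (see \cite{FY}), there are $N$ and $C$ such that
\[
|\Theta_k(p)|\le C^{|k|}\max_{|j|\le N}|\Theta_j(p)|\qquad(p\in\cK,\ |k|>N).
\]
Since $r$ is infinitesimal, at finite $\tau$ the terms with $|k|>N$ are negligible compared with $\max_{|j|\le N}|\Theta_j(p)|r^{|j|}$, and so are their $\tau$-derivatives. This maximum is comparable to $\epsilon(p)/r$. So $s_p$ is a $\delta$-sheet, and its defect has degree at most $N$.

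(b) In the variable $\tau$, equation \eqref{eq:prolong} for $s/r$ has coefficients with finite derivatives. Its last term is $O(\delta/r)$, with all derivatives. In particular all $\tau$-derivatives of $s/r$ of positive order are finite. Along rays, $(s,ds)$ solves the system that defines $s_p$, up to this last term. Apply Gronwall's inequality to that system and to its derivatives in $v$. We get $s-s_p=O(\delta)$ with all $\tau$-derivatives, and hence $\epsilon(p)=O(\delta)$.

(c) Let $\ell=\delta+|s'-s|+r|ds'-ds|$, evaluated at $\tau=0$. Subtract the two equations \eqref{eq:prolong}. By Gronwall's inequality, $(s'-s)/\ell$ and all its $\tau$-derivatives are finite. Let $\psi_0$ be its standard part. Linearizing $\Phi$ gives
\[
[d\psi_0]=\st(\delta/\ell)\,(\alpha'-\alpha).
\]
Suppose $\delta=o(\ell)$. Then $[d\psi_0]=0$, so $d^2\psi_0=0$ by the injectivity above. So $\psi_0$ is a nonzero affine map that vanishes on a set affinely spanning $E$, which is impossible. Hence $\ell=O(\delta)$, and the claim follows.

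(d) The map $\varphi$ is a standard analytic diffeomorphism preserving $\cG$. So it pulls back the function $\Phi$ of the second chart to an analytic matrix multiple of the function $\Phi$ of the first. At $(\st z,E)$, this matrix is the map induced by $D\gamma$ on $\Hom(E,W)/\cA$. The statements about sheets and defects now follow from the chain rule. The last statement holds because $D\varphi$ is infinitely close to $D\gamma$, and the tangent planes of the sheets are infinitely close to $E$ and $D\gamma(E)$.
\end{proof}

\end{document}
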